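\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sq}{\mathsf q}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\supp}{supp}
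\DeclareMathOperator{\prop}{prop}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title[$\ell^p$-coarse Baum--Connes conjecture]{$\ell^p$-coarse Baum--Connes conjecture for spaces without expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a metric space with bounded geometry that contains no expander satisfies the coarse Baum--Connes conjecture, as well as its $\ell^p$-analogue for every $p\in[1,\infty)$. This applies in particular to bounded geometry spaces that coarsely embed into a Banach space with rational Property (H).
\end{abstract}
\maketitle

\section{Introduction}

An elliptic operator on a complete noncompact manifold is usually not Fredholm, but it has a higher index in the $K$-theory of the Roe algebra \cite{Roe,WYbook}. The coarse Baum--Connes conjecture predicts that this $K$-theory is determined by topology. Let $X$ be a discrete metric space with bounded geometry, so that the closed balls satisfy $N_R\coloneqq\sup_{x}|B(x,R)|<\infty$ for every $R$. The conjecture asserts that the assembly map
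\[
\lim_{r\to\infty}K_*(P_r(X))\longrightarrow K_*(C^*(X)),
\]
defined on the $K$-homology of the Rips complexes, is an isomorphism. Its injectivity, known as the coarse Novikov conjecture, gives obstructions to positive scalar curvature.

Yu proved the conjecture for spaces that coarsely embed into Hilbert space \cite{Yu00}. Wang, Xie, Yu and Zhu extended this to the targets $\ell^q$, $1\leq q<\infty$ \cite{WXYZ}, and Deng and Tian reduced certain direct integrals of metric spaces to that case \cite{DT}. The conjecture is also known for certain relative expanders \cite{DWY} and for extensions of coarsely embeddable groups \cite{DG}. For targets with the Property (H) of Kasparov and Yu \cite{KY}, and for Hadamard manifolds, the available theorems give injectivity \cite{CWY,SW}. In the negative direction, surjectivity fails for certain expanders \cite{HLS,WY12}, and a counterexample to injectivity has recently been announced \cite{OAI}.

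In this paper, we prove that no embedding hypothesis is needed once expanders are excluded. Recall that an \emph{expander} is a sequence of finite graphs $G_n$ of uniformly bounded degree, with $|G_n|\to\infty$, for which there is $h>0$ such that at least $h|A|$ edges leave every set $A$ of at most $|G_n|/2$ vertices. We say that $X$ \emph{contains an expander} if there are an expander $(G_n)$, a number $R$, and injective maps $G_n\to X$ that send adjacent vertices to points at distance at most $R$. These maps need not be coarse embeddings.

\begin{theorem}\label{thm:main}
Let $X$ be a discrete metric space with bounded geometry that contains no expander. Then $X$ satisfies the coarse Baum--Connes conjecture.
\end{theorem}

Thus every counterexample with bounded geometry contains an expander. The hypothesis is strictly weaker than that of \cite{WXYZ}. It follows from coarse embeddability into $\ell^q$ (see Section \ref{sec:embed}), whereas Arzhantseva and Tessera constructed spaces that contain no expander and coarsely embed into no $\ell^q$ with $q<\infty$ \cite{AT}. By descent \cite{Roe}, Theorem \ref{thm:main} gives the Novikov conjecture for every group that has a finite classifying space and contains no expander.

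The $\ell^p$-analogue of the conjecture was proved by Zhang and Zhou for spaces of finite asymptotic dimension \cite{ZZ}, and Chung and Nowak showed that it fails for certain expanders \cite{CN}. The main theorem of \cite{WXYZ} establishes it, for Roe algebras acting on mixed $\ell^p$-$\ell^2$ spaces, when $X$ coarsely embeds into $\ell^q$. We use the same algebras. Theorem \ref{thm:main} is the case $p=2$ of the following result.

\begin{theorem}\label{thm:lp}
Let $X$ be a discrete metric space with bounded geometry that contains no expander. Then $X$ satisfies the $\ell^p$-coarse Baum--Connes conjecture (Conjecture \ref{conj}) for every $p\in[1,\infty)$.
\end{theorem}

Guo, Luo and Wang proved that the assembly maps of \cite{ZZ} and \cite{WXYZ} are equivalent for $1<p<\infty$ \cite{GLuoW}. In this range, Theorem \ref{thm:lp} therefore holds for both versions.

\begin{corollary}\label{cor}
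Let $X$ be a discrete metric space with bounded geometry. The conclusions of Theorems \ref{thm:main} and \ref{thm:lp} hold in each of the following cases.
\begin{enumerate}
\item $X$ coarsely embeds into a Banach space with rational Property (H).
\item $X$ coarsely embeds into a complete CAT(0) space whose tangent cones embed isometrically into Hilbert spaces.
\item $X$ is a connected graph with sublinear separation profile.
\end{enumerate}
\end{corollary}

Part (1) covers $\ell^q$ and the Schatten $q$-classes for $1\leq q<\infty$ \cite{KY}, separable Banach lattices of finite cotype \cite{CW}, and separable Banach spaces whose unit spheres embed uniformly into Hilbert space \cite{CWZ}. Its conclusion is integral although its hypothesis is rational. Part (2) covers all Hadamard manifolds and the Hilbert--Hadamard spaces of \cite{GWY}, with no admissibility assumption.

We do not claim that the conjecture fails for every space that contains an expander. However, our hypothesis is exactly the condition under which the ghost obstruction of \cite{HLS} disappears. Let $G^*(Y)$ be the ideal of ghost operators in $C^*(Y)$, and let $\cK$ denote the compact operators.

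\begin{theorem}\label{thm:ghost}
A discrete metric space $X$ with bounded geometry contains no expander if and only if $K_*(\cK)\to K_*(G^*(Y))$ is an isomorphism for every $Y\subset X$.
\end{theorem}

For $\ell^q$-embeddable spaces, the $K$-theory of ghost ideals was studied in \cite{GLiW}.

The main new step is Proposition \ref{prop:Bott}, which produces slowly varying Bott maps on Euclidean spaces from the mere absence of expanders. To every probability measure $w$ on a finite subset of $X$ we attach a slowly varying map into a Euclidean space, which separates distant points on $w$-average. No single one of these maps need be an embedding. We therefore include $w$ among the variables of the Bott map, and let a fixed point equation select it. Families of Lipschitz maps into Euclidean spaces were introduced into index theory by Connes, Gromov and Moscovici \cite{CGM}, and Bott elements on spaces of probability measures appear in the work of Kasparov and Skandalis \cite{KS}. Expanders are known to obstruct such families \cite{Dr} and Property (H) \cite{BGLMPS}; Proposition \ref{prop:Bott} may be regarded as a converse. The analytic part of the proof adapts the Bott--Dirac method of \cite{Yu00} and \cite[Chapter 12]{WYbook}, and it takes the mixed norms from \cite{WXYZ}.

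The Bott maps are constructed in Section \ref{sec:Bott}. Section \ref{sec:CBC} recalls the conjecture and proves Theorem \ref{thm:lp}. Corollary \ref{cor} and Theorem \ref{thm:ghost} are proved in Section \ref{sec:appl}.

\section{Bott maps for spaces without expanders}\label{sec:Bott}

In this section, $X$ has bounded geometry and contains no expander. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_\infty$ for the associated supremum norm. Our goal is the following statement.

\begin{proposition}\label{prop:Bott}
For all $R,\varepsilon>0$ there is $S>0$ with the following property. For every nonempty finite $F\subset X$ there are $N\geq1$, $\lambda>0$ and continuous maps $\xi_x\colon\R^N\to\R^N$, $x\in F$, such that
\begin{enumerate}
\item each $\xi_x-\lambda\,\id$ is bounded;
\item $\|\xi_x-\xi_y\|_\infty\leq6$ for all $x,y$, and $\|\xi_x-\xi_y\|_\infty\leq\varepsilon$ if $d(x,y)\leq R$;
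\item the compact sets $\Omega_x=\{v:|\xi_x(v)|\leq1\}$ satisfy $\dist(\Omega_x,\Omega_y)>3$ if $d(x,y)>S$.
\end{enumerate}
\end{proposition}

\subsection{Partitions with small boundary}

Fix $R>0$. An \emph{edge} is an unordered pair of distinct points at distance at most $R$, and $\cE(F)$ is the set of edges contained in $F$. The components of the graph $(F,\cE(F))$ are the \emph{$R$-components} of $F$. We write $\Prob(F)$ for the simplex of probability measures on a finite set $F$. Given $w\in\Prob(F)$, a partition of $F$ is \emph{$(w,S)$-admissible} if each part $A$ satisfies $w(A)\leq1/4$ or $\diam A\leq S$. A partition \emph{cuts} an edge if it separates the two endpoints.

The next proof sorts points by the order of magnitude of their weights, a device familiar from the study of weighted hyperfiniteness; compare \cite{Elek}.

\begin{lemma}\label{lem:partition}
For all $R,\varepsilon>0$ there is $S>0$ such that, for every finite $F\subset X$, every $w\in\Prob(F)$ and every $\nu\in\Prob(\cE(F))$, some $(w,S)$-admissible partition cuts a set of edges of $\nu$-measure at most $\varepsilon$.
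\end{lemma}

\begin{proof}
Put $L=8N_R/\varepsilon$ and $h=\varepsilon e^{-L}/32$. There is $n_0\geq1$ such that every finite $A\subset X$ with $|A|>n_0$ splits into two nonempty sets $A',A''$ joined by at most $h\min\{|A'|,|A''|\}$ edges. Otherwise a sequence of graphs $(A,\cE(A))$ would be an expander contained in $X$. Let $S=n_0R$.

Given $F,w,\nu$, define positive weights
\[
m(x)=w(x)+\frac1{|F|}+\sum_{y:\{x,y\}\in\cE(F)}\nu(\{x,y\}).
\]
Then $m(F)=4$ and $\nu(\{x,y\})\leq\min\{m(x),m(y)\}$.

Choose $\theta\in[0,1)$ uniformly at random, and partition $F$ according to the value of $\lfloor\theta+L^{-1}\log m(x)\rfloor$. An edge $\{x,y\}$ with $m(x)\leq m(y)$ is cut with probability at most $L^{-1}\log(m(y)/m(x))$, and
\[
\nu(\{x,y\})\log\frac{m(y)}{m(x)}\leq m(x)\log\frac{m(y)}{m(x)}\leq m(y).
\]
The expected measure of the cut edges is therefore at most $4N_R/L=\varepsilon/2$. Fix $\theta$ for which this measure is at most $\varepsilon/2$. Within each part, the values of $m$ differ by a factor of at most $e^L$.

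As long as some part $A$ has $m(A)>1/4$ and $|A|>n_0$, split it into $A',A''$ as above. The newly cut edges have measure at most
\[
h\min\{|A'|,|A''|\}\max_A m\leq he^L\min\{m(A'),m(A'')\}.
\]
Whenever a point falls on the lighter side of a split, the weight of its part is at least halved. Since $m(F)=4$, this happens to each point at most four times. All the splits together therefore cut edges of measure at most $4he^Lm(F)=\varepsilon/2$.

Finally, replace each part by its $R$-components, which cuts no further edge. Every resulting part has either $w(A)\leq m(A)\leq1/4$ or diameter at most $n_0R$.
\end{proof}

\subsection{A continuous family of kernels}

We remove $\nu$ by duality, as is done in the characterizations of coarse embeddability in \cite{Os,Te}.

\begin{lemma}\label{lem:kernel}
Let $R,\varepsilon,S$ be as in Lemma \ref{lem:partition}, and let $F\subset X$ be finite and nonempty. There are positive semidefinite $F\times F$ matrices $\kappa_w$, depending continuously on $w\in\Prob(F)$, with entries in $[0,1]$ and diagonal entries $1$, such that $\kappa_w(x,y)\geq1-\varepsilon$ if $d(x,y)\leq R$, and
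\begin{equation}\label{eq:kernel}
\sum_{y\in F\setminus B(x,S)}\kappa_w(x,y)\,w(y)\leq\frac13\qquad\text{for all }x\in F.
\end{equation}
\end{lemma}

\begin{proof}
Fix $w$. By Lemma \ref{lem:partition} and von Neumann's minimax theorem, there is a random $(w,S)$-admissible partition that cuts each edge with probability at most $\varepsilon$. If there are no edges, take the partition into points. Let $\kappa^w(x,y)$ be the probability that $x$ and $y$ lie in the same part. The matrix $\kappa^w$ is an average of block diagonal matrices whose blocks consist of ones, so it is positive semidefinite.

In an admissible partition, the points of the part of $x$ that lie outside $B(x,S)$ have $w$-measure at most $1/4$. Hence $\sum_{y\notin B(x,S)}\kappa^w(x,y)w'(y)$ is at most $1/4$ for $w'=w$, and at most $1/3$ for all $w'$ in a neighborhood $O_w$ of $w$. Take a finite partition of unity $(\rho_i)$ on $\Prob(F)$ with $\supp\rho_i\subset O_{w_i}$, and set $\kappa_w=\sum_i\rho_i(w)\kappa^{w_i}$. For fixed $w$, all the required conditions are preserved by convex combinations.
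\end{proof}

\subsection{Proof of Proposition \ref{prop:Bott}}

\begin{proof}
Apply Lemma \ref{lem:kernel} with $R$ and $\varepsilon^2/32$. Call the resulting constant $S_0$, and put $S=2S_0$. Extend $\kappa_w$ to all $w\in\R^F$ by the nearest point retraction onto $\Prob(F)$. The vectors
\[
\phi_x(w)=4\kappa_w^{1/2}\delta_x\in\R^F
\]
depend continuously on $w$, have norm $4$, and satisfy
\begin{equation}\label{eq:phi}
|\phi_x(w)-\phi_y(w)|^2=32\,(1-\kappa_w(x,y)).
\end{equation}
Define a bounded continuous map $\mu\colon\R^F\times\R^F\to\R^F$ by
\[
\beta_y(w,u)=\max\{0,\,2-|u-\phi_y(w)|\},\qquad
\mu(w,u)=\frac{\sum_y\beta_y(w,u)\,\delta_y}{\max\{1,\sum_y\beta_y(w,u)\}},
\]
and consider the sets
\[
\Gamma_x=\{(w,u):w=\mu(w,u),\ |u-\phi_x(w)|\leq1\}.
\]

We claim that $\Gamma_x\cap\Gamma_{x'}=\emptyset$ if $d(x,x')>S$. Let $(w,u)\in\Gamma_x$. Then $\beta_x(w,u)\geq1$, so $w=\mu(w,u)$ is a probability measure. Every $y\in\supp w$ satisfies $|u-\phi_y(w)|<2$, and hence $|\phi_x(w)-\phi_y(w)|<3$. By \eqref{eq:phi}, this gives $\kappa_w(x,y)>23/32$. Now \eqref{eq:kernel} shows that
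\[
w(F\setminus B(x,S_0))\leq\frac13\cdot\frac{32}{23}<\frac12.
\]
Two disjoint balls cannot both have $w$-measure greater than $1/2$, so the claim follows.

For $\Lambda\geq1$, put
\[
\eta_x^\Lambda(w,u)=\bigl(\Lambda(w-\mu(w,u)),\ u-\phi_x(w)\bigr).
\]
The sets $\{|\eta_x^\Lambda|\leq1\}$ are compact and decrease to $\Gamma_x$ as $\Lambda\to\infty$. Since $F$ is finite, we can fix $\Lambda$ so large that the sets belonging to $x$ and $x'$ are disjoint whenever $d(x,x')>S$. Let $N=2|F|$ and
\[
\xi_x(v_1,v_2)=\eta^\Lambda_x(\lambda v_1/\Lambda,\ \lambda v_2),\qquad v_1,v_2\in\R^F.
\]
Part (1) holds because $\mu$ and $\phi_x$ are bounded. The first component of $\xi_x$ does not depend on $x$, so (2) follows from \eqref{eq:phi}, whatever the value of $\Lambda$. Finally, the sets $\Omega_x$ are the dilates by $\lambda^{-1}$ of fixed compact sets, which are disjoint for points at distance greater than $S$. Thus (3) holds for small $\lambda$.
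\end{proof}

\section{$\ell^p$-coarse Baum--Connes conjecture for spaces without expanders}\label{sec:CBC}

This section contains the proof of Theorem \ref{thm:lp}. We fix $p\in[1,\infty)$ and a space $X$ with bounded geometry. Replacing $d$ by $\lceil d\rceil$, we assume that $d$ takes integer values.

\subsection{Geometric Banach algebras and the assembly map}

The Rips complex $P_r(X)$ is the set of probability measures on $X$ whose supports have diameter at most $r$. We give all these complexes the Kantorovich metric
\[
d(z,z')=\sup\Bigl\{\sum_xf(x)(z(x)-z'(x)):f\colon X\to\R\text{ is $1$-Lipschitz}\Bigr\}.
\]
On $P_r(X)$ we have $d(z,z')\geq\frac12\|z-z'\|_1$, and $d(z,z')\leq r\|z-z'\|_1$ when the supports meet. So this metric is uniformly equivalent to the usual spherical metric, and $x\mapsto\delta_x$ is a coarse equivalence. The algebras below depend on the metric only through these two features.

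Let $Z_r$ be the set of points of $P_r(X)$ with rational coordinates, and let $Z=\bigcup_rZ_r$. Put $\N=\{0,1,\dots\}$ and $H=\ell^2(\N)$. For a nonzero separable Hilbert space $\cH$, set
\[
\sM_\cH=\ell^p(Z\times\N,H\otimes\cH),\qquad\sM=\sM_\C.
\]
Each $A\subset Z$ determines a coordinate projection $\chi_A$. An operator $T$ is \emph{supported in $A$} if $T=\chi_AT\chi_A$. Its propagation is
\[
\prop T=\sup\{d(z,z'):\chi_{\{z\}}T\chi_{\{z'\}}\neq0\},
\]
with $\prop0=0$. An operator supported in $Z_r$ is \emph{locally compact} if $\chi_AT$ and $T\chi_A$ are compact for all bounded $A$.

We follow \cite[Section 3.1]{WXYZ}. The Roe algebra $C^p(P_r(X))$ is the norm closure of the locally compact operators on $\sM$ that are supported in $Z_r$ and have finite propagation. The localization algebra $C^p_L(P_r(X))$ is the closure of the bounded, uniformly continuous paths $(T(t))_{t\geq0}$ of such operators with $\prop T(t)\to0$.

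\begin{conjecture}[$\ell^p$-coarse Baum--Connes conjecture for $X$]\label{conj}
Evaluation at $t=0$ induces an isomorphism
\[
\lim_{r\to\infty}K_*(C_L^p(P_r(X)))\longrightarrow\lim_{r\to\infty}K_*(C^p(P_r(X)))=K_*(C^p(X)).
\]
\end{conjecture}

For $p=2$ this is the usual conjecture \cite{Yu97,WYbook}.

\begin{definition}
Let $\cO_{alg}(X;\cH)$ be the algebra of bounded Lipschitz paths $(T(t))_{t\geq0}$ of locally compact operators on $\sM_\cH$, all supported in a common $Z_r$, such that
\[
T(0)=0,\qquad\sup_t\prop T(t)<\infty,\qquad\lim_{t\to\infty}\prop T(t)=0.
\]
Let $\cO(X;\cH)$ be its closure in the supremum norm. We omit $\cH$ when $\cH=\C$.
\end{definition}

Evaluation at zero has the bounded linear section $T\mapsto\max\{0,1-t\}T$. Together with piecewise linear interpolation in $t$, this shows that $\cO(X)$ is the closure of the increasing union of the kernels of the evaluation maps. By exactness and continuity of $K$-theory, Conjecture \ref{conj} is equivalent to
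\begin{equation}\label{eq:goal}
K_*(\cO(X))=0.
\end{equation}

We need two norm estimates. Choose a point $o(z)\in\supp z$ for each $z\in Z$. For $x,y\in X$, write $\chi_x=\chi_{o^{-1}(x)}$ and $T_{xy}=\chi_xT\chi_y$. If $T_{xy}=0$ whenever $d(x,y)>R$, then H\"older's inequality gives
\begin{equation}\label{eq:Schur}
\|T\|\leq N_R\sup_{x,y}\|T_{xy}\|.
\end{equation}
The vector-valued Marcinkiewicz--Zygmund inequality \cite[Theorem 3.7]{WXYZ} states that a bounded operator $T$ on $\sM$ induces a bounded operator $T\otimes1$ on $\sM_\cH$, with
\begin{equation}\label{eq:MZ}
\|T\otimes1\|\leq K_G\|T\|
\end{equation}
for a universal constant $K_G$. If $T$ is compact and $T'$ is a compact operator on $\cH$, then $T\otimes T'$ is compact, as one sees by approximating $T'$ by finite rank operators.

Next we collect some standard facts about the $K$-theory of complex Banach algebras. For such an algebra $\fB$, let $\fB_\infty$ be the quotient of the bounded sequences in $\fB$ by the null sequences. Recall that $K_1(C(\T,\fB))\cong K_1(\fB)\oplus K_0(\fB)$ naturally, where $\T$ is the circle.

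\begin{lemma}\label{lem:K}
Let $\fB$ be a Banach algebra.
\begin{enumerate}
\item If $\fB=I+J$ for closed ideals $I,J$, and the $K$-groups of $I$, $J$ and $I\cap J$ vanish, then $K_*(\fB)=0$.
\item Let $J$ be a closed ideal in a unital Banach algebra that contains elements $v,v^\dagger$ with $vv^\dagger v=v$ and $v^\dagger vv^\dagger=v^\dagger$. Let $\varphi\colon\fB\to J$ be a bounded homomorphism on whose image $v^\dagger v$ acts as a two-sided identity. Then $\varphi$ and $v\varphi(\cdot)v^\dagger$ induce the same map on $K$-theory.
\item The inclusion $\fB\to\fB_\infty$ by constant sequences is injective on $K$-theory.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\fB/I\cong J/(I\cap J)$. In (2), the two homomorphisms are conjugate in $M_2(J)$ by the invertible multiplier
\[
\begin{pmatrix}v&1-vv^\dagger\\1-v^\dagger v&v^\dagger\end{pmatrix}.
\]
For (3), let $u$ be an invertible matrix over $C(\T,\fB)^+$ whose class vanishes over $C(\T,\fB_\infty)^+$. After stabilization, its image is a finite product of exponentials. Lifting the exponents, we obtain products of exponentials $u_k$ over $C(\T,\fB)^+$ with $\sup_k\|u_k^{-1}\|<\infty$ and $u_k\to u$. Hence $[u]=0$.
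\end{proof}

Let $\sq$ be a rank one projection on $\cH$. After identifying $H\otimes\cH$ with $H$, the map $T\mapsto T\otimes\sq$ becomes conjugation by an isometry of $H$. Parts (2) and (3) therefore show that
\begin{equation}\label{eq:corner}
\cO(X)\longrightarrow\cO(X;\cH)_\infty,\qquad T\longmapsto(T\otimes\sq)_k,
\end{equation}
is injective on $K$-theory.

Call a space \emph{sparse} if its $R$-components are finite for every $R$. The following reduction is standard for $p=2$; see \cite[Section 12.5]{WYbook}.

\begin{lemma}\label{lem:sparse}
If $K_*(\cO(Y))=0$ for every sparse $Y\subset X$, then $K_*(\cO(X))=0$.
\end{lemma}

\begin{proof}
For $Y\subset X$, let $Q_Y$ be the coordinate projection of $\{z:\supp z\subset Y\}$. Then $\cO(Y)=Q_Y\cO(X)Q_Y$ and $Q_YQ_{Y'}=Q_{Y\cap Y'}$. Let $B(Y,c)$ be the $c$-neighborhood of $Y$. The closure $I_Y$ of $\bigcup_c\cO(B(Y,c))$ is an ideal of $\cO(X)$. It consists of those $T$ for which $Q_{B(Y,c)}TQ_{B(Y,c)}\to T$. Consequently, $I_Y\cap I_{Y'}$ is the closure of $\bigcup_c\cO(B(Y,c)\cap B(Y',c))$.

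Fix $x_0\in X$, and let $Y$ and $Y'$ be the sets on which $\lfloor d(x,x_0)^{1/2}\rfloor$ is even and odd, respectively. Multiplication by $\chi_{o^{-1}(Y)}$ and $\chi_{o^{-1}(Y')}$ shows that $\cO(X)=I_Y+I_{Y'}$. The spaces $B(Y,c)$, $B(Y',c)$ and their intersection are sparse. The result follows from continuity of $K$-theory and Lemma \ref{lem:K}(1).
\end{proof}

\subsection{Bott--Dirac operators}

The maps in Proposition \ref{prop:Bott} are only continuous, so we use a bounded form of the Bott--Dirac operator.

Grade $L^2(\R^N,\bigwedge^*\C^N)$ by even and odd forms, and let $e^0$ be the projection onto the odd forms. We write $1_U$ for multiplication by the characteristic function of a Borel set $U$. The Euclidean propagation $\prop_E T$ is the infimum of those $\delta$ for which $\dist(U,U')>\delta$ implies $1_UT1_{U'}=0$. Let $c(v)=v\wedge{}+v\lrcorner$ be Clifford multiplication, and let $D=d+d^*$. For integers $k\geq1$, put
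\[
D_k=f(D/k),\qquad f(s)=\frac2\pi\int_0^s\frac{1-\cos t}{t^2}\,dt.
\]
The function $f$ is odd and increasing, tends to $\pm1$ at $\pm\infty$, and has Fourier transform supported in $[-1,1]$. Thus $D_k$ is an odd self-adjoint contraction that anticommutes with $c(v)$ for every constant vector $v$. Moreover, $\prop_ED_k\leq1/k$, and $[D_k,g]$ and $g(D_k^2-1)$ are compact for all $g\in C_0(\R^N)$ \cite[Chapter 10]{HR}.

For $v\in\R^N$, set
\[
\hat v=\frac v{\max\{1,|v|\}},\qquad\gamma(v)=1-|\hat v|^2,\qquad\alpha(v)=\sqrt{(1+\gamma(v))(1+\gamma(v)^2)}\;\hat v.
\]
Then $|\alpha|^2+\gamma^4=1$, and $\gamma$ vanishes outside the unit ball. The Lipschitz constants of $\alpha$ and $\gamma$ are bounded independently of $N$.

\begin{lemma}\label{lem:BD}
Let $\xi\colon\R^N\to\R^N$ be continuous, with $\xi-\lambda\,\id$ bounded for some $\lambda>0$. Put $\Omega=\{|\xi|\leq1\}$. The odd self-adjoint operator
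\[
\Phi_k(\xi)=c(\alpha\circ\xi)+(\gamma\circ\xi)\,D_k\,(\gamma\circ\xi)
\]
has the following properties.
\begin{enumerate}
\item $\|\Phi_k(\xi)\|\leq2$, $\prop_E\Phi_k(\xi)\leq1/k$, and $\|\Phi_k(\xi)-\Phi_k(\xi')\|\leq C\|\xi-\xi'\|_\infty$ for an absolute constant $C$.
\item $\Phi_k(\xi)$ commutes with $1_\Omega$, and $\Phi_k(\xi)^2-1$ is compact and supported in $\Omega$.
\item The part of $\Phi_k(\xi)$ that maps even forms to odd forms has Fredholm index $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\|c(v)\|=|v|$. Abbreviate $\alpha\circ\xi$ and $\gamma\circ\xi$ to $\alpha$ and $\gamma$, and let $c_i$ be Clifford multiplication by the $i$th basis vector. Then
\[
\Phi_k(\xi)^2-1=\gamma\Bigl(\sum_ic_i[\alpha_i,D_k]+[D_k,\gamma^2]D_k+\gamma^2(D_k^2-1)\Bigr)\gamma.
\]
We have $\gamma=1_\Omega\gamma$, and $\Omega$ is compact. In this formula we may therefore replace $\alpha_i$ by a compactly supported continuous function that agrees with it on $\Omega$. This proves (2).

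By (1) and (2), the segment from $\xi$ to $\lambda\,\id$ gives a norm continuous path of Fredholm operators. So assume that $\xi=\lambda\,\id$. Modulo compact operators, $\Phi_k(\xi)$ equals $c(\alpha)+(1-c(\alpha)^2)^{1/2}D_k$. This is the standard formula \cite[Proposition 18.10.1]{Bl} for the Kasparov product of the Bott element of $\R^N$, represented by $c(\alpha)$, with the Dirac element, represented by $D_k$. By Bott periodicity \cite[\S5]{Ka}, this product is $1\in KK(\C,\C)$.
\end{proof}

In the next proposition, $E$ is a countable disjoint union of Euclidean spaces, placed at infinite distance from one another, and $\cH$ is the Hilbert space of $L^2$-forms on $E$. We keep the notation $e^0$, $1_U$ and $\prop_E$, and we let $\sq$ be the projection onto the span of one nonzero even form.

\begin{proposition}\label{prop:idem}
There is an absolute constant $C_0$ with the following property. Suppose that $X$ is sparse and contains no expander, and let $R,\varepsilon>0$. Then there are $S>0$, a space $E$ as above, compact sets $\Omega_x\subset E$, and idempotents $e_{x,k}(s)$ on $\cH$, for $x\in X$, $k\geq1$ and $s\in[0,1]$, such that
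\begin{enumerate}
\item $\dist(\Omega_x,\Omega_y)>3$ if $d(x,y)>S$;
\item $e_{x,k}(s)-e^0$ is compact, $\|e_{x,k}(s)\|\leq C_0$, and $e_{x,k}$ is $C_0$-Lipschitz in $s$;
\item $\|e_{x,k}(s)-e_{y,k}(s)\|\leq C_0\varepsilon$ if $d(x,y)\leq R$;
\item $e_{x,k}(0)-e^0$ is supported in $\Omega_x$ and has Euclidean propagation at most $5/k$;
\item $e_{x,k}(1)=e^0+\sq$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:Bott} to each $R$-component $F$ of $X$, and let $E$ be the disjoint union of the resulting Euclidean spaces. This gives $S$, $\xi_x$, $\Omega_x$ and (1).

For $\xi$ as in Lemma \ref{lem:BD}, let $\Phi_+$ and $\Phi_-$ be the restrictions of $\Phi_k(\xi)$ to even and odd forms. Put $L_+=1-\Phi_-\Phi_+$ and $L_-=1-\Phi_+\Phi_-$, and form the usual index idempotent
\[
e_k(\xi)=\begin{pmatrix}L_+^2&L_+(1+L_+)\Phi_-\\\Phi_+L_+&1-L_-^2\end{pmatrix}.
\]
Extend it by $e^0$ over the other components of $E$. The entries are polynomials of degree at most five in $\Phi_\pm$. By Lemma \ref{lem:BD}, $e_k(\xi)$ is bounded and Lipschitz in $\xi$, with absolute constants. The difference $e_k(\xi)-e^0$ is compact, is supported in $\{|\xi|\leq1\}$, and has Euclidean propagation at most $5/k$. Finally, $[e_k(\xi)]-[e^0]=1$ in $K_0(\cK)$.

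Choose a point $x_F$ in each component $F$. For $x\in F$, the path $e_{x,k}$ is a concatenation of three paths. The first is
\[
s\longmapsto e_k\bigl((1-s)\xi_x+s\xi_{x_F}\bigr).
\]
By Proposition \ref{prop:Bott}(2), it satisfies (2), (3) and (4). It ends at $e=e_k(\xi_{x_F})$. The other two paths will depend only on $F$ and $k$, so (3) is automatic for them.

The second path is the segment from $e$ to its range projection $P=e(1+e-e^*)^{-1}$. It consists of idempotents, and it stays in $e^0+\cK$ because $e-e^*$ is compact.

For the third path, note that $P$ and $P'=e^0+\sq$ have compact difference and relative index zero. Hence $P'P$ and $(1-P')(1-P)$ are Fredholm of index zero between the corresponding ranges. After finite rank corrections, their sum is an invertible $g\in1+\cK$ with $gP=P'g$. The unitary $g|g|^{-1}$ also intertwines $P$ and $P'$. It has the form $\exp(iM)$ with $M$ compact, self-adjoint and of norm at most $\pi$. We take $s\mapsto\exp(isM)P\exp(-isM)$. All three paths have absolutely bounded norms and Lipschitz constants.
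\end{proof}

\subsection{Twisted algebras and their $K$-theory}\label{sec:twisted}

Fix $S$, $E$, $\cH$ and $(\Omega_x)$ as in Proposition \ref{prop:idem}, together with a number $R'>0$. For $U\subset E$, let $U^\delta$ be its closed $\delta$-neighborhood. For $Y\subset X$, put $\Omega_Y=\bigcup_{y\in Y}\Omega_y$. To each $v\in E$ we attach the set
\[
X_v=\bigcup\{B(y,R'):y\in X,\ v\in\Omega_y^1\}.
\]
With $S'=R'+S$, Proposition \ref{prop:idem}(1) gives
\begin{equation}\label{eq:Xv}
y\in X_v\subset B(y,S')\qquad\text{whenever }v\in\Omega_y^1.
\end{equation}
The operators $1_U$ act on $\sM_\cH$, so $\prop_E$ makes sense there. Let $\Pi$ be the contractive idempotent on $\sM_\cH$ that multiplies the value at $(z,n)$ by the characteristic function of $\{v\in E:\supp z\subset X_v\}$.

\begin{definition}
Let $A_{alg}$ be the algebra of sequences $(T_k)_{k\geq1}$ in $\cO_{alg}(X;\cH)$ such that
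\begin{enumerate}
\item the norms and the Lipschitz constants of the paths $T_k$ are bounded in $k$;
\item $T_k=\Pi T_k\Pi$ for all $k$;
\item $\sup_t\prop_ET_k(t)\to0$ as $k\to\infty$.
\end{enumerate}
Let $A$ be the closure of its image in $\cO(X;\cH)_\infty$. For $U\subset E$, put
\[
A(U)=\{T\in A:1_{U^\delta}T=T\text{ for every }\delta>0\}.
\]
\end{definition}

Multiplication by the characteristic function of a Borel subset of $E$ preserves $A$. By (3), every $T\in A$ satisfies
\[
1_{U^\delta}T=1_{U^\delta}T1_{U^{2\delta}},\qquad T1_{U^\delta}=1_{U^{2\delta}}T1_{U^\delta}.
\]
Thus $A(U)$ can equally be defined by multiplication on the right, and it is a closed two-sided ideal of $A$. Multiplying by the characteristic functions of $\{v:\dist(v,U)\leq\dist(v,U')\}$ and of its complement, we obtain
\begin{equation}\label{eq:sum}
A(U\cup U')=A(U)+A(U').
\end{equation}

\begin{proposition}\label{prop:vanish}
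$K_*(A(\Omega_X))=0$.
\end{proposition}

We first treat separated subsets of $X$, by a variant of the Eilenberg swindles in \cite{Yu97}.

\begin{lemma}\label{lem:swindle}
Suppose that distinct points of $Y\subset X$ are at distance greater than $S$. For every $U\subset E$, the algebra $J=A(\Omega_Y)\cap A(U)$ satisfies $K_*(J)=0$.
\end{lemma}

\begin{proof}
The sets $\Omega_y^1$, $y\in Y$, are at mutual distance greater than $1$. Let $O$ be their union, and put $\sN=\Pi1_O\sM_\cH$. Call $(T_k)\in A_{alg}$ \emph{diagonal} if each $T_k$ equals $1_OT_k1_O$ and commutes with $1_{\Omega_y^1}$ for all $y\in Y$. For any sequence in $A_{alg}$, the compression $1_OT_k1_O$ has these properties for large $k$. So the classes of diagonal sequences are dense in $1_OA1_O$, an algebra that contains $J$. We regard their values as operators on $\sN$.

For $y\in Y$, let $\sN_{y,z,n}$ be the Hilbert space of vectors located at $(z,n)$ and supported in $\{v\in\Omega_y^1:\supp z\subset X_v\}$. By \eqref{eq:Xv}, it is zero unless $\supp z\subset B(y,S')$. For fixed $z$, this leaves at most $N_{S'}$ values of $y$. Hence the norm of $\sN$ is equivalent to that of the $\ell^p$-direct sum of the spaces $\sN_{y,z,n}$. We use the latter norm in this proof.

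\emph{Step 1: contracting the supports.} Fix an injection $\iota\colon Z\times\N^3\to\N$. For $j,l\in\N$, put $\sigma_{j,l}=\min\{1,j/(l+1)\}$. Then
\begin{equation}\label{eq:sigma}
|\sigma_{j+1,l}-\sigma_{j,l}|\leq\frac1{l+1},\qquad|\sigma_{j,l+1}-\sigma_{j,l}|\leq\frac1{l+1}.
\end{equation}
Write $g_{y,\sigma}(z)=(1-\sigma)z+\sigma\delta_y$. If $z$ and $z'$ are supported in $B(y,S')$, the definition of the metric gives
\begin{equation}\label{eq:contract}
d\bigl(g_{y,\sigma}(z),g_{y,\sigma'}(z')\bigr)\leq(1-\sigma)\,d(z,z')+S'|\sigma-\sigma'|.
\end{equation}
Let $V_{j,l}$ move each vector of $\sN_{y,z,n}$, without changing its value in $H\otimes\cH$, to the location $(g_{y,\sigma_{j,l}}(z),\iota(z,n,j,l))$. The result lies in $\sN$ because $y\in X_v$ for $v\in\Omega_y^1$. Thus the $V_{j,l}$ are isometries of $\sN$ whose ranges occupy disjoint sets of summands. Let $V_{j,l}^\dagger$ act by the Hilbert space adjoints on these summands, and by zero on all other summands.

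For $t\in[l,l+1]$, set
\[
V_j(t)=\cos\bigl(\tfrac\pi2(t-l)\bigr)V_{j,l}+\sin\bigl(\tfrac\pi2(t-l)\bigr)V_{j,l+1},
\]
and define $V_j^\dagger(t)$ in the same way. Then $V_i^\dagger(t)V_j(t)=\delta_{ij}$. The row $(V_j(t))_j\colon\ell^p(\N,\sN)\to\sN$ and the column $(V_j^\dagger(t))_j\colon\sN\to\ell^p(\N,\sN)$ have norm at most $2$ and are Lipschitz in $t$. Each $V_j(t)$ and $V_j^\dagger(t)$ has propagation at most $S'$ and commutes with all characteristic functions of Borel subsets of $E$.

\emph{Step 2: the infinite sum.} Let $(T_k)$ be diagonal, and extend $T_k$ by zero to $t<0$. For $\theta\in[0,1]$, define
\[
\Sigma_\theta(T_k)(t)=\sum_{j\geq0}V_j(t)\,T_k(t-j-\theta)\,V_j^\dagger(t).
\]
For each $t$ the sum is finite, so it is locally compact. It vanishes at $t=0$. Its norm is at most $4\|T_k\|$, its Lipschitz constant is bounded in $k$, and its Euclidean propagation is at most $\sup_t\prop_ET_k(t)$.

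We check that its propagation tends to zero. Let $t\in[l,l+1]$. The $j$th term vanishes unless $t'=t-j-\theta>0$. In that case
\[
1-\sigma_{j,l}\leq1-\sigma_{j,l+1}=\frac{l+2-j}{l+2}\leq\frac{t'+3}{t+1}.
\]
Since $T_k$ preserves the index $y$, the estimates \eqref{eq:sigma} and \eqref{eq:contract} give
\[
\prop\Sigma_\theta(T_k)(t)\leq\sup_{t'\geq0}\Bigl(\min\Bigl\{1,\frac{t'+3}{t+1}\Bigr\}\prop T_k(t')\Bigr)+\frac{S'}{l+1}.
\]
The function $\prop T_k(t')$ is bounded and tends to zero, so the right side is bounded and tends to zero as $t\to\infty$.

Thus $\Sigma_\theta$ preserves diagonal sequences. It is multiplicative, and it extends to a bounded endomorphism of $1_OA1_O$. It commutes with multiplication by characteristic functions on $E$, so it preserves $J$. On diagonal sequences it is Lipschitz in $\theta$, uniformly in $k$. By density, $\Sigma_0$ and $\Sigma_1$ are homotopic endomorphisms of $J$.

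\emph{Step 3: the swindle.} Put
\[
W(t)=\sum_{j\geq0}V_{j+1}(t)V_j^\dagger(t),\qquad W^\dagger(t)=\sum_{j\geq0}V_j(t)V_{j+1}^\dagger(t).
\]
These are bounded Lipschitz paths. By \eqref{eq:sigma} and \eqref{eq:contract}, their propagation is at most $2S'/(l+1)$ on $[l,l+1]$. The paths $V_0$ and $V_0^\dagger$ have propagation zero. Multiplication by any of these four paths preserves diagonal sequences and commutes with characteristic functions on $E$. Hence they belong to the idealizer of $J$ in $C_b([0,\infty),\mathcal B(\sN))_\infty$. We have
\[
\Sigma_0(T)=V_0TV_0^\dagger+W\Sigma_1(T)W^\dagger,
\]
and the two summands are orthogonal homomorphisms. Moreover $V_0^\dagger V_0=1$, and $W^\dagger W=\sum_jV_jV_j^\dagger$ acts as the identity on the image of $\Sigma_1$. Lemma \ref{lem:K}(2) gives $(\Sigma_0)_*=\id+(\Sigma_1)_*$ on $K_*(J)$. By Step 2, $K_*(J)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanish}]
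A greedy coloring partitions $X$ into sets $Y_1,\dots,Y_{N_S}$, each satisfying the hypothesis of Lemma \ref{lem:swindle}. Let $U_i=\Omega_{Y_1}\cup\dots\cup\Omega_{Y_i}$ and $U_0=\emptyset$. By \eqref{eq:sum}, $A(U_i)=A(U_{i-1})+A(\Omega_{Y_i})$. By Lemma \ref{lem:swindle}, both $A(\Omega_{Y_i})$ and $A(\Omega_{Y_i})\cap A(U_{i-1})$ have trivial $K$-theory. Lemma \ref{lem:K}(1) and induction show that $K_*(A(U_i))=0$ for every $i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lp}}\label{sec:proof}

It remains to move a given $K$-theory class into a twisted algebra. The twisted algebra is allowed to depend on the class.

\begin{proof}
We prove \eqref{eq:goal}. Subspaces of $X$ contain no expander, so by Lemma \ref{lem:sparse} we may assume that $X$ is sparse. It suffices to show that $K_1(C(\T,\cO(X)))=0$.

Represent a class by an invertible matrix $1+a$, where the entries of $a$ are trigonometric polynomials with coefficients in $\cO_{alg}(X)$. Given $\delta\in(0,1)$, choose $b$ of the same kind with $\|1+b-(1+a)^{-1}\|<\delta$. Choose $r,R>0$ such that all values of $a$ and $b$ are supported in $Z_r$, and such that $a_{xy}=b_{xy}=0$ if $d(x,y)>R$. Apply Proposition \ref{prop:idem} with $R$ and $\varepsilon=\delta/N_R$. Form the algebra $A$ of Section \ref{sec:twisted} with $R'=2R+r$.

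On $\sM_\cH$, write $a,b$ for $a\otimes1,b\otimes1$, and consider the idempotents
\[
e=e_k(s)=\sum_{x\in X}\chi_x\otimes e_{x,k}(s).
\]
They have propagation zero and norm at most $C_0$, and they are $C_0$-Lipschitz in $s$. Below, $\approx$ means equality up to an error of norm at most $C\delta$, where $C$ depends only on $a$. We have
\[
[a,e]_{xy}=a_{xy}\otimes\bigl(e_{y,k}(s)-e_{x,k}(s)\bigr).
\]
So \eqref{eq:Schur}, \eqref{eq:MZ} and Proposition \ref{prop:idem}(3) give $[a,e]\approx0$, and likewise $[b,e]\approx0$. Therefore
\[
(1+ae)(1+be)=1+(a+b+ab)e+a[e,b]e\approx1.
\]
The same holds with the two factors exchanged. It also holds with $e$ replaced by $e^0$, which commutes with $a$ and $b$. Define
\begin{equation}\label{eq:tau}
\tau_k(s)=1+a(e-e^0)(1+be^0),\qquad\tau_k'(s)=1+(1+ae^0)\,b\,(e-e^0).
\end{equation}
Then $\tau_k(s)\approx(1+ae)(1+be^0)$ and $\tau'_k(s)\approx(1+ae^0)(1+be)$. Consequently, if $\delta$ was chosen small enough in terms of $a$, then
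\begin{equation}\label{eq:inv}
\|\tau_k(s)\tau_k'(s)-1\|\leq\tfrac12,\qquad\|\tau_k'(s)\tau_k(s)-1\|\leq\tfrac12
\end{equation}
for all $k$ and $s$.

The blocks $a_{xy}\otimes(e_{y,k}(s)-e^0)$ of $a(e-e^0)$ are compact, and so are those of $b(e-e^0)$. Multiplication by $e$ or $e^0$ does not increase propagation. Hence the coefficients of $\tau_k(s)-1$ and $\tau'_k(s)-1$ lie in $\cO_{alg}(X;\cH)$. They are bounded, and Lipschitz in both $s$ and $t$, uniformly in $k$. By \eqref{eq:inv}, $\tau(s)=(\tau_k(s))_k$ is a continuous path of invertible matrices over $C(\T,\cO(X;\cH)_\infty)^+$.

At $s=1$ we have $e-e^0=\sq$ and $\sq e^0=0$. Thus $\tau(1)=1+a\otimes\sq$ is the image of $1+a$ under \eqref{eq:corner}.

At $s=0$, substitute $e-e^0=\sum_y\chi_y\otimes(e_{y,k}(0)-e^0)$ in \eqref{eq:tau}. In either formula, the term belonging to $y$ is supported in $\{z:\supp z\subset B(y,R')\}$. By Proposition \ref{prop:idem}(4), this term is also supported in $\Omega_y$ and has Euclidean propagation at most $5/k$. Since $B(y,R')\subset X_v$ for $v\in\Omega_y$, it is unchanged by multiplication by $\Pi$ on either side. Therefore $\tau(0)-1$ and $\tau'(0)-1$ are matrices over $C(\T,A(\Omega_X))$. By \eqref{eq:inv}, $\tau(0)$ is invertible over the unitization of this algebra, and its class vanishes by Proposition \ref{prop:vanish}.

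It follows that $[\tau(1)]=0$. Since \eqref{eq:corner} is injective on $K$-theory, $[1+a]=0$.
\end{proof}

\section{Coarsely embeddable spaces and ghost operators}\label{sec:appl}

\subsection{Proof of Corollary \ref{cor}}\label{sec:embed}

A real Banach space $V$ has \emph{rational Property (H)} \cite{KY} if the following objects exist: increasing finite dimensional subspaces $V_j$ with dense union, increasing subspaces $W_j$ of a real Hilbert space with $\dim W_j=\dim V_j$, and a uniformly continuous map $\psi$ between the unit spheres of $\bigcup V_j$ and $\bigcup W_j$ that maps the sphere of each $V_j$ to that of $W_j$ with nonzero degree. For $\ell^q$ one takes the Mazur map.

In each case of the corollary we must exclude expanders. This is essentially known: see \cite{BGLMPS} for (1), \cite{IN} for (2) and \cite{Hume} for (3). We include the arguments because our expanders need not be coarsely embedded.

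\begin{proof}
For (1) and (2), suppose that $X$ contains an expander $(G_n)$. Composing with the coarse embedding gives maps $g_n$ from $G_n$ to the target that send adjacent vertices to points at distance at most some fixed $L$. By bounded geometry, the preimages of balls of a fixed radius have uniformly bounded cardinality. We obtain a contradiction by finding a ball of fixed radius whose preimage contains at least half of $G_n$. We use the Poincar\'e inequality for expanders: there is $C$ such that
\begin{equation}\label{eq:Poincare}
\frac1{|G_n|}\sum_{x\in G_n}\|\varphi(x)\|^2\leq C\max_{x\sim y}\|\varphi(x)-\varphi(y)\|^2
\end{equation}
for all $n$ and every map $\varphi$ of mean zero from $G_n$ to a Hilbert space.

In case (1), we may move the values of $g_n$ by at most $1$, enlarging $L$, so that they lie in some $V_j$. The map $\Psi(v)=\min\{1,\|v\|\}\,\psi(v/\|v\|)$, with $\Psi(0)=0$, is uniformly continuous on $\bigcup V_j$. Choose $\rho$, independently of $n$, such that $\|\Psi(v)-\Psi(v')\|^2\leq1/(2C)$ whenever $\|v-v'\|\leq L/\rho$. The map
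\[
V_j\to W_j,\qquad v\longmapsto\frac1{|G_n|}\sum_{x\in G_n}\Psi\Bigl(\frac{v-g_n(x)}\rho\Bigr),
\]
is within distance $1/2$ of $\psi(v/\|v\|)$ on a large sphere. Since the degree is nonzero, it vanishes at some point $v_0$. Apply \eqref{eq:Poincare} to the summands at $v_0$. At most half of them have norm $1$, so at least half of the vertices are mapped into the ball of radius $\rho$ about $v_0$.

In case (2), let $b$ minimize $\sum_xd(\,\cdot\,,g_n(x))^2$. Embed the tangent cone at $b$ in a Hilbert space, with its apex at the origin. The logarithm map $\log_b$ is $1$-Lipschitz and preserves distances from $b$. Put $\varphi=\log_b\circ g_n$. The first variation formula, along the geodesic from $b$ to $g_n(y)$, gives $\sum_x\langle\varphi(x),\varphi(y)\rangle\leq0$. Summing over $y$ shows that $\varphi$ has mean zero. By \eqref{eq:Poincare}, at least half of the vertices are mapped into the ball of radius $\sqrt{2C}L$ about $b$.

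In case (3), let $R\geq1$. The graph $(X,\cE(X))$ has bounded degree and is quasi-isometric to $X$, so its separation profile is also sublinear \cite{BST}. By \cite[Theorem 1.3]{Hume}, a graph of bounded degree has sublinear separation profile if and only if no sequence of its subgraphs is an expander.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ghost}}

Here $p=2$, and we represent $C^*(Y)$ on $\ell^2(Y,H)$. An element $T$ is a \emph{ghost} if $\|T_{xy}\|\to0$ as $(x,y)\to\infty$. By bounded geometry and approximation by operators of finite propagation, this is equivalent to $\|T\chi_y\|\to0$ as $y\to\infty$. The map in Theorem \ref{thm:ghost} is an isomorphism exactly when $K_*(G^*(Y)/\cK)=0$.

\begin{proof}
Suppose that $X$ contains no expander. The proof of Lemma \ref{lem:sparse} applies to the algebras $G^*(Y)/\cK$, with $Q_Y=\chi_Y$. So we may assume that $Y$ is sparse. Represent a class in $K_1(C(\T,G^*(Y)/\cK))$ by $1+a$, with inverse $1+b$ modulo compact operators, where $a$ and $b$ are matrices over $C(\T,G^*(Y))$.

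Approximate $a$ and $b$ by operators of finite propagation. By \eqref{eq:Schur}, we can then choose $R$ and $\varepsilon$ in Proposition \ref{prop:idem} so that the commutators of $a$ and $b$ with $e(s)=\sum_y\chi_y\otimes e_{y,1}(s)$ are as small as we wish. Define $\tau(s)$ and $\tau'(s)$ on $\ell^2(Y,H\otimes\cH)$ by \eqref{eq:tau}. They differ from $1$ by ghosts in the Roe algebra of this module.

The norm limits of operators supported on finite subsets of $Y$ form an ideal in the $C^*$-algebra generated by all operators of finite propagation. This ideal meets the Roe algebra in $\cK$, and the computation leading to \eqref{eq:inv} is valid modulo it. Hence $\tau(s)$ is a path of invertibles modulo $\cK$, ending at $1+a\otimes\sq$.

We claim that $T=a(e(0)-e^0)$ is compact. Let $Y'\subset Y$ be a set whose points are at mutual distance greater than $S$. The operators $T\chi_y=a\chi_y\otimes(e_{y,1}(0)-e^0)$, $y\in Y'$, are supported on disjoint subsets $\Omega_y$ of $E$. Thus
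\[
\|T\chi_{Y'}\|\leq(C_0+1)\sup_{y\in Y'}\|a\chi_y\|.
\]
Since $Y$ is a disjoint union of $N_S$ such sets and $a$ is a ghost, $T$ is the norm limit of the compact operators $T\chi_F$, with $F$ finite. So $\tau(0)=1$ modulo $\cK$, and $[1+a\otimes\sq]=0$. Lemma \ref{lem:K}(2) now gives $[1+a]=0$.

For the converse we use the ghost projection of \cite{HLS}. Suppose that $X$ contains an expander, and identify the vertices of $G_n$ with their images. After passing to a subsequence, bounded geometry allows us to choose nonempty sets $Y_n\subset G_n$ with
\[
|Y_n|/|G_n|\to1,\qquad d(Y_n,Y_1\cup\dots\cup Y_{n-1})>n.
\]
Put $Y=\bigcup Y_n$. Let $\Delta_n$ be the compression to $\ell^2(Y_n)$ of the Laplacian of $G_n$, and let $Q_n$ be the projection onto the constants in $\ell^2(Y_n)$. The spectral gap gives $\Delta_n\geq c(1-Q_n)$ for a fixed $c>0$, while $\|\Delta_nQ_n\|\to0$. Modulo compact operators, $\bigoplus Q_n$ is therefore a continuous function of the finite propagation operator $\bigoplus\Delta_n$.

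Tensoring with a rank one projection on $H$ gives a projection $Q\in C^*(Y)$. It is a ghost because $|Y_n|\to\infty$. Taking diagonal blocks defines a homomorphism $C^*(Y)/\cK\to\prod_n\cK/\bigoplus_n\cK$, which sends $[Q]$ to the nonzero class $(1,1,\dots)\in\prod\mathbb Z/\bigoplus\mathbb Z$. Hence $K_0(G^*(Y)/\cK)\neq0$.
\end{proof}

\end{document}
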